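\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\rto}{\dasharrow}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\newtheorem{claim}{Claim}

\title[Cremona equivalence is undecidable]{Cremona equivalence of surfaces in $\PP^3$ is undecidable}
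\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether two reduced surfaces in $\PP^3$, given by equations with algebraic coefficients, are Cremona equivalent. More precisely, every recursively enumerable equivalence relation is realized by Cremona equivalence on a computable sequence of members of a one--parameter family of surfaces. Each of these surfaces is the union of an elliptic surface and a contractible divisor. The problem is likewise undecidable for hypersurfaces in $\PP^r$, for every $r\ge3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ and $D'$ be reduced subschemes of the complex projective space $\PP^r$. They are called \emph{Cremona equivalent} if some birational map $g\colon\PP^r\rto\PP^r$ is a local isomorphism at the generic point of every component of $D$ and carries the set of components of $D$ onto that of $D'$. To recognize when this happens is the \emph{equivalence problem} of Cremona geometry.

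The embedding plays a role only for divisors:

\begin{theorem}[Mella--Polastri \cite{MP1}, Mella \cite{Me4}]
Two reduced subschemes of $\PP^r$ of codimension at least two are Cremona equivalent if and only if they are birational.
\end{theorem}

For plane curves the subject is classical. The model for a satisfactory answer is the following criterion.

\begin{theorem}[Coolidge \cite{Coo}, Kumar--Murthy \cite{KM}]\label{thm:KM}
Let $D$ be an irreducible plane curve and let $\tilde D\subset S$ be an embedded resolution. Then $D$ is Cremona equivalent to a line if and only if $|K_S+\tilde D|=|2K_S+\tilde D|=\emptyset$.
\end{theorem}

Models of minimal degree of arbitrary irreducible plane curves are described in \cite{CC1,MP2}. Reducible curves are harder, because a contracted component leaves behind a proper or infinitely near point, which a later transformation may blow up again. Calabri and Ciliberto record these points in a \emph{cluster}, and prove:

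\begin{theorem}[Calabri--Ciliberto \cite{CC2}]\label{thm:CC}
Let $D$ be a connected, reduced curve on a smooth, projective, rational surface $S$, such that $(S,D)$ has log Kodaira dimension $-\infty$. Given any cluster on $S$, some birational map to a smooth surface contracts $D$ and does not blow up the cluster.
\end{theorem}

In $\PP^3$ there are results on cones \cite{Me3}, on rational quartics \cite{MeQ} and on surfaces equivalent to a plane \cite{MP2}. Recently Mella \cite{Me25} exhibited a rational surface of negative log Kodaira dimension which is not equivalent to a plane, so Theorem \ref{thm:KM} does not extend literally. This leaves room for finer invariants, or for some other procedure:

\begin{problem}\label{prob}
Is there an effective criterion for the Cremona equivalence of reduced surfaces in $\PP^3$?
\end{problem}

We show that there is none. Theorem \ref{thm:main} says that, for every $r\ge3$ and every recursively enumerable equivalence relation $\approx$ on $\NN$, there is a computable sequence $D_0,D_1,\ldots$ of reduced hypersurfaces of $\PP^r$ such that
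\[
D_i\ \text{is Cremona equivalent to}\ D_j\quad\Longleftrightarrow\quad i\approx j.
\]
The $D_i$ belong to a single one--parameter family defined over a number field, and each has thirteen components. In \S\ref{sec:appl} we deduce that the Cremona class of one fixed surface can be undecidable. We also deduce that no computable sequence of invariants is complete, and that the degree of a transformation between two equivalent surfaces has no computable bound.

Clusters are the source of the phenomenon. For $r=3$, twelve of the components of $D_i$ can be contracted simultaneously, and what remains is an elliptic surface independent of $i$ (Proposition \ref{prop:contr}). So all the information lies in the infinitely near subvarieties left behind by the contraction. The theorem does not cover irreducible surfaces or plane curves, and it says nothing on the decidability of contractibility.

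Some other existence problems in algebraic geometry are known to be undecidable, such as the existence of a rational section over $\PP^2$ \cite{KR}, or of an automorphism sending a given point into a given subvariety \cite{Po1}. See \cite{Po2} for a survey, where the question is raised for birational equivalence. Truong \cite{Tr} showed that the existence of a birational map of bounded degree is decidable. We have found no undecidability result for Cremona equivalence in the literature.

The proof runs as follows. One component is an elliptic surface, with generic fibre a plane cubic $E$ over $k=\CC(\PP^1)$. Together with seven other components, it forces every equivalence to be a word in explicit transformations indexed by the Mordell--Weil group $E(k)\cong\ZZ^8$. Such a word acts on the normal bundle of $E$ through a rational function, whose divisor is a finitely supported function on $\ZZ^8$. The last five components lie over five fibres and impose equations on this function. We choose them so that the solutions give flows on a graph which simulates a counter machine. The tools are developed in \S\ref{sec:prel} and \S\ref{sec:cubic}, and they are assembled in \S\ref{sec:thm}.

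Several ideas come from elsewhere. Proposition \ref{prop:G} adapts the classical untwisting by Bertini involutions on del Pezzo surfaces of degree two (see \cite{Isk}). The action of Cremona transformations on the infinitesimal neighbourhoods of a curve was studied by Gizatullin \cite{Giz}. Lesieutre \cite{Le} used blow--ups to cut a group down to a complicated subgroup. The simulation of machines by piecewise affine maps is due to Minsky \cite{Mi} and Conway \cite{Con}. Adler \cite{Ad} turned Diophantine equations into linear ones by multiplying the coefficients of a series by a polynomial. To control $E(k)$ we use theorems of Graber--Starr \cite{GS} and Andr\'e \cite{An}.

\subsection*{Notation}
Varieties and maps are complex unless another field is named, and $\Qb\subset\CC$. Linear equivalence is written $\sim$. An element $F$ of the group ring $\ZZ[\Lambda]$ of an abelian group $\Lambda$ is written $\sum_nF(n)X^n$. A prime on a rational function of $u$ denotes its derivative.

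\section{Preliminaries}\label{sec:prel}

\subsection{Prime divisors}\label{ss:prime}
A \emph{prime divisor} of a function field $K$ is the valuation defined by an irreducible divisor on a normal model of $K$. A birational selfmap $g$ acts on prime divisors by $g(v)=v\circ g^*$. Two finite sets of prime divisors are \emph{equivalent} if some $g$ carries one onto the other. A reduced hypersurface $D\subset\PP^r$ defines such a set $V(D)$, and Cremona equivalence of hypersurfaces is equivalence of these sets.

Let $\Omega(v)$ be the space of rational forms of top degree with at most a simple pole along $v$ and no pole along any other prime divisor of $K$. It is preserved by every $g$ which fixes $v$. If $v$ is a smooth divisor $D$ on a smooth projective model $X$, then $(X,D)$ has canonical singularities, so $\Omega(v)=H^0(X,K_X+D)$. If moreover $X$ is rational and $\dim X\ge2$, the residue identifies this space with $H^0(D,K_D)$.

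The next lemma allows us to work with arbitrary prime divisors. Its proof is Gromov's argument for the uniform rationality of blow--ups (\cite[p.~885]{Gr}, \cite{BB}), applied to several points at once.

\begin{lemma}\label{lem:real}
Let $\kappa$ be a field of characteristic zero and $V$ a finite set of prime divisors of $\kappa(\PP^r)$. There are a Cremona transformation $g$ and a reduced hypersurface $D$, both defined over $\kappa$, with $g(V)=V(D)$.
\end{lemma}

\begin{proof}
By Hironaka's theorem, all members of $V$ are divisors on a variety obtained from $\PP^r$ by blowing up smooth centres. Consider the following property of a variety: every finite set of points has a neighbourhood isomorphic to an open subset of $\A^r$. It holds for $\PP^r$, and it is enough to show that it passes from $X$ to the blow--up $\tilde X$ along a smooth centre $Z$ of dimension $c\le r-2$.

Take finitely many points of $\tilde X$, which we may assume closed, and let $\Sigma$ be their image in $X$. We may assume that $X$ is open in $\A^r$. Let $\bar Z$ be the closure of $Z$, and let $\pi\colon\A^r\to\A^{c+1}$ be the projection onto the first $c+1$ coordinates of a general linear system of coordinates. Then $\pi|_{\bar Z}$ is finite. For a geometric point $q$ of $\Sigma$, its fibre over $\pi(q)$ is the reduced point $q$ if $q\in Z$, and is empty otherwise. Hence $\pi|_{\bar Z}$ is a closed immersion over an affine neighbourhood $W$ of $\pi(\Sigma)$. Over $W$ the ideal of $\bar Z$ is therefore
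\[
(f,\ x_{c+2}-h_{c+2},\ \ldots,\ x_r-h_r),\qquad f,h_j\in\cO(W).
\]
The chart of the blow--up with coordinates $(x_j-h_j)/f$ is $W\times\A^{r-c-1}$. It contains the given points which do not lie over $Z$. It contains the point corresponding to a normal direction $\nu$ at $q\in Z$ as soon as $\pi$ is injective on the span of $T_qZ$ and $\nu$. This holds for the given points because $\pi$ is general.
\end{proof}

\subsection{The graph of a polynomial}\label{ss:graph}
For $P\in\ZZ[m,m']$, let $\mathfrak G(P)$ be the following bipartite graph. Its vertices are two copies of $\ZZ$, called \emph{rows} and \emph{columns}, and row $m$ is joined to column $m'$ when $P(m,m')=0$. A \emph{flow} from row $s$ to row $s'$ is a finitely supported function $f\colon\ZZ^2\to\QQ$ such that
\begin{equation}\label{eq:flow}
Pf=0,\qquad \sum_{m'}f(m,m')=\delta_{m,s'}-\delta_{m,s},\qquad \sum_mf(m,m')=0.
\end{equation}
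A path from $s$ to $s'$, with alternating signs on its edges, gives an integral flow. Conversely, if a flow exists, then $s$ and $s'$ are connected. To see this, sum $f$ over the edges of the connected component of $s$, once by rows and once by columns.

\begin{lemma}\label{lem:graph}
Let $\approx$ be a recursively enumerable equivalence relation on $\NN$. There is a non--zero $P\in\ZZ[m,m']$ such that:
\begin{enumerate}
\item[(i)] the two ends of every edge of $\mathfrak G(P)$ have the same parity;
\item[(ii)] for every $B>0$ there is a computable sequence of even integers $s_i>B$ such that the rows $s_i$ and $s_j$ are connected if and only if $i\approx j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate the pairs in $\approx$, and let $\approx_l$ be the equivalence relation generated by the first $l$ of them. Take a total recursive function $h$ with $h(2^i3^l)=2^{i'}3^{l+1}$, where $i'$ is the least element of the $\approx_{l+1}$--class of $i$. For any $l$, the forward orbits of $2^i3^l$ and $2^j3^l$ under $h$ meet if and only if $i\approx j$.

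By Minsky's theorem \cite{Mi}, there is a program with two counters which, started with contents $(2^x,0)$, stops with contents $(2^{h(x)},0)$. Each of its instructions is of one of two kinds. It may increase a counter and pass to a state $q'$. Or it may decrease a counter and pass to $q'$ if that counter is positive, and pass to $q''$ otherwise. Add a new initial state $q_0$, and let the stop state, and no other, lead back to $q_0$.

Represent the contents $(c_1,c_2)$ by the integer $3^{c_1}5^{c_2}$. If $c\in\{3,5\}$ is the prime attached to a counter, an increase is the rule $(q,\nu)\mapsto(q',c\nu)$. A conditional decrease consists of the rules
\[
(q,c\nu)\mapsto(q',\nu),\qquad (q,c\nu+\beta)\mapsto(q^\beta,\nu)\mapsto(q'',c\nu+\beta)\quad(0<\beta<c),
\]
where the $q^\beta$ are auxiliary states. Let $\nu$ range over $\ZZ$ and number the states from $0$ to $q_{\max}$. We obtain a selfmap $\delta$ of $\{0,\ldots,q_{\max}\}\times\ZZ$, described by finitely many rules
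\begin{equation}\label{eq:rule}
(q,\alpha\nu+\beta)\mapsto(q',\alpha'\nu+\beta'),\qquad \alpha,\alpha'\in\{1,3,5\}\ \text{coprime}.
\end{equation}
The forward $\delta$--orbits of $(q_0,3^{2^x})$ and $(q_0,3^{2^{x'}})$ meet exactly when the forward $h$--orbits of $x$ and $x'$ do.

Choose distinct primes $\ell,\ell'>\max\{5,q_{\max}\}$. Attach to $(q,\nu)$ the row $2(\ell\nu+q)$ and the column $2(\ell'\nu+q)$. To each rule \eqref{eq:rule}, and to each trivial rule $(q,\nu)\mapsto(q,\nu)$, attach the line parametrized by
\[
\nu\longmapsto\bigl(2\ell(\alpha\nu+\beta)+2q,\ 2\ell'(\alpha'\nu+\beta')+2q'\bigr).
\]
Let $P$ be an equation of the union of these lines. Since $\ell\alpha$ and $\ell'\alpha'$ are odd and coprime, the integral points of such a line are those with $2\nu\in\ZZ$. Both coordinates are even if $\nu\in\ZZ$, and both are odd otherwise. This proves (i).

The even edges join the row of a configuration to its own column and to the column of its image under $\delta$. So the rows of two configurations are connected if and only if their forward orbits meet. For (ii), let $s_i$ be the row of $(q_0,3^{2^x})$ with $x=2^i3^l$, for a fixed large $l$.
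\end{proof}

\section{Cremona transformations preserving a cubic}\label{sec:cubic}

\subsection{The group}\label{ss:group}
Let $k$ be a field of characteristic zero. Let $E\subset\PP^2_k$ be a smooth cubic with affine equation
\[
z:=y^2-x^3-ax-b=0,\qquad ab\ne0,
\]
with its point at infinity $O$ as origin. Let $S$ be the blow--up of $O$ and of the next six points infinitely near to $O$ along $E$, and write $E$ also for the proper transform. Then $E\sim-K_S$ and $E^2=2$.

The line at infinity and the first six exceptional curves become $(-2)$--curves $R_0,R_1,\ldots,R_6$ on $S$. They are disjoint from $E$ and form a diagram of type $E_7$. The last exceptional curve $L$ meets $E$ transversally, at $O$. Hence the orthogonal complement of the $R_i$ in $\Pic(S)$ is $\ZZ E$.

Let $G$ be the group of birational selfmaps of $S$, defined over $k$, which fix the prime divisor $E$ and permute the prime divisors $R_0,\ldots,R_6$. It contains $\iota\colon(x,y)\mapsto(x,-y)$.

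For $p=(x_p,y_p)\in E(k)$, the curves
\begin{equation}\label{eq:pencil}
z=\tau(x-x_p)
\end{equation}
form a pencil of Weierstrass cubics through $p$. Let $T_p$ be the Cremona transformation which subtracts $p$ in the group law of each of them. Put $T_O={\rm id}$ and $U_p=T_p^2$. Note that $\iota T_p\iota=T_{-p}=T_p^{-1}$.

\begin{prop}\label{prop:G}
The group $G$ is generated by $\iota$ and the $U_p$ with $p\in E(k)$.
\end{prop}

\begin{proof}
First we check that $U_p\in G$. If $2p=O$, then $U_p={\rm id}$. Otherwise \eqref{eq:pencil} is a pencil in $|E|$ with base points $\pm p$. Blowing them up gives a relatively minimal elliptic surface, on which $T_p$ is an automorphism preserving each fibre. The $R_i$ and the line $x=x_p$ support a fibre of type $\tilde E_7$. This diagram has only two symmetries, so $U_p$ fixes each $R_i$.

Now let $g\in G$. Over $\bar k$, take birational morphisms $\alpha,\beta\colon\tilde S\to S$ from a smooth surface, with $\beta=g\alpha$ and with no $(-1)$--curve contracted by both. Let $\tilde E$ be the proper transform of $E$. The space $\Omega(E)$ is spanned by one form, whose divisor on $\tilde S$ is $\Delta-\tilde E$, where $\Delta\ge0$ is contracted by both $\alpha$ and $\beta$. If $\alpha$ blew up a point off the proper transform of $E$, then $\Delta$ would contain all curves over that point, and among them a $(-1)$--curve. So all the centres lie on proper transforms of $E$, and $\tilde E\sim-K_{\tilde S}$.

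In particular $\alpha^*R_i$ is the proper transform of $R_i$, so $\beta^*E\cdot\alpha^*R_i=0$. Therefore
\[
\beta^*E\sim d\,\alpha^*E-\sum m_jZ_j,\qquad m_j\ge0,
\]
where the $Z_j$ are the total transforms of the exceptional curves of $\alpha$. The $m_j$ are the multiplicities of the system $\cL\subset|dE|$ obtained by pulling back $|E|$ via $g$. This system is defined over $k$ and has no fixed components. From $(\beta^*E)^2=\beta^*E\cdot\tilde E=2$ we get
\begin{equation}\label{eq:noether}
\sum m_j^2=2d^2-2,\qquad\sum m_j=2d-2.
\end{equation}
We use induction on $d\ge1$.

Suppose $d=1$, so that $\beta^*E\sim\alpha^*E$. A $(-1)$--curve contracted by $\alpha$ meets $\tilde E$ and is orthogonal to $\beta^*E$, so $\beta$ would contract it too. Hence $g$ is an automorphism of $S$. It acts trivially on $\Pic(S)$, because the diagram $E_7$ has no non--trivial symmetry. Thus $g$ comes from a projectivity preserving $E$ and $O$. Since $ab\neq0$, it is ${\rm id}$ or $\iota$.

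Suppose $d>1$. By \eqref{eq:noether}, exactly one multiplicity $m$ exceeds $d$. Being the largest, it belongs to a proper point $p$ of $E\subset S$. Being unique, this point is defined over $k$. As $\cL\cdot L=d$, we have $p\ne O$. If $p$ had order two, then \eqref{eq:pencil} with $\tau=-3x_p^2-a$ would be an irreducible member of $|E|$ singular at $p$, which gives $2m\le2d$. So $2p\neq O$.

The Bertini involution $\sigma=\iota U_{-p}$ acts on the curves \eqref{eq:pencil} by $q\mapsto-q-2p$. It fixes the section $-p$, so it is an automorphism of the blow--up of $S$ at $p$. It does not fix the exceptional curve $Z$, by the case $d=1$. On the lattice $\langle E,Z\rangle$ orthogonal to the $R_i$, it fixes the anticanonical class $E-Z$, so it changes the sign of the orthogonal class $E-2Z$. Hence $\sigma^*E\sim3E-4Z$ and $\sigma^*Z\sim2E-3Z$. Passing from $g$ to $g\sigma$ therefore replaces $d$ by $3d-2m<d$.
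\end{proof}

\subsection{Words}\label{ss:words}
A \emph{word} in an abelian group $\Lambda$ is a finite sequence $w=(p_1,\ldots,p_l)$ of elements of $\Lambda$. Words are multiplied by concatenation, and $w^{-1}=(-p_l,\ldots,-p_1)$. We set
\[
F_w=\sum_{j=1}^lX^{2(p_1+\cdots+p_{j-1})}\bigl(X^{3p_j}-X^{-p_j}\bigr)\in\ZZ[\Lambda].
\]
We call $w$ \emph{closed} if $\sum p_j=0$, and \emph{null} if in addition $F_w=0$. For closed words $w,w'$ the definition gives
\begin{equation}\label{eq:F}
F_{ww'}=F_w+F_{w'},\quad F_{w^{-1}}=-F_w,\quad F_{(p)w(-p)}=X^{2p}F_w,\quad F_{(p,p,-2p)}=\Theta(X^p),
\end{equation}
where
\[
\Theta(Y)=Y^{-2}+Y^3+Y^5-Y^{-1}-Y-Y^6.
\]
Observe that $\Theta(\exp\xi)=-12\xi^3+\cdots$. If $\Lambda=E(k)$, we put $g_w=U_{p_l}\circ\cdots\circ U_{p_1}$. By Proposition \ref{prop:G}, every element of $G$ has the form $g_w$ or $\iota g_w$.

\subsection{The cuspidal cubic}\label{ss:cusp}
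Let $C$ be the complex cubic $y^2=x^3$. The function $u=x/y$ identifies the group of smooth points of $C$ with $(\CC,+)$, and $x=u^{-2}$ on $C$. Let $\bar\cO$ be the local ring of the plane along $C$. It has coefficient field $\CC(u)$ and parameter $\zeta=u^2(y^2-x^3)$.

For $v\in\CC$, let $\bar T_v$ subtract the point $(v:1:v^3)$ on each cubic of the pencil
\begin{equation}\label{eq:pencil0}
y^2=x^3+\tau(1-v^2x).
\end{equation}
Thus $\bar T_0={\rm id}$. Define $\bar U_v=\bar T_v^2$, and $\bar g_w$ for a word $w$ in $\CC$, as before. On $C$ the map $\bar U_v$ is $u\mapsto u-2v$. It preserves $\tau$, and $\zeta\equiv(u^2-v^2)\tau$ modulo $\zeta^2$. So along $C$ it multiplies $\zeta$ by
\begin{equation}\label{eq:mult}
\frac{(u-2v)^2-v^2}{u^2-v^2}=\frac{u-3v}{u+v}.
\end{equation}
Consequently, for a closed word $w$, we have modulo $\zeta^2$
\[
\bar g_w^*u\equiv u+\Psi_w\zeta,\qquad\bar g_w^*\zeta\equiv\phi_w\zeta,\qquad\text{where}\quad\phi_w=\prod_v(u-v)^{F_w(v)}.
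\]
The first congruence defines $\Psi_w\in\CC(u)$. For closed $w,w'$ one has
\begin{equation}\label{eq:cocycle}
\Psi_{ww'}=\Psi_w+\phi_w\Psi_{w'}.
\end{equation}

Every $\bar T_v$ preserves the form
\[
\frac{dx\wedge dy}{y^2-x^3}=\frac{dx}{2y}\wedge\frac{d\tau}{\tau}=-\bigl(1+c(u)\zeta+\cdots\bigr)\,du\wedge\frac{d\zeta}{\zeta},
\]
where $c(u)\in\CC(u)$. Comparing terms of order one in $\zeta$, we find that
\begin{equation}\label{eq:area}
\phi_w=1\quad\Longrightarrow\quad\bar g_w^*\zeta\equiv\zeta-\Psi_w'\zeta^2\pmod{\zeta^3}.
\end{equation}

We need a large supply of functions $\Psi_w$ coming from null words.

\begin{lemma}\label{lem:nonzero}
There is a null word $w$ in $\ZZ$ with $\Psi_w\ne0$.
\end{lemma}

\begin{proof}
Suppose not. Commutators of closed words are null, so \eqref{eq:cocycle} gives
\[
\Psi_w(1-\phi_{w'})=\Psi_{w'}(1-\phi_w)
\]
for all closed words in $\ZZ$. Since $\phi_{(1,1,-2)}\ne1$, there is a unique $\gamma\in\CC(u)$ with $\Psi_w=\gamma(1-\phi_w)$ for all of them. Equivalently, $\xi=u+\gamma\zeta$ is the unique lift of $u$ to $\bar\cO/\zeta^2$ which is fixed by all these $\bar g_w$. For $v\in\ZZ$ the map $\bar U_v$ normalizes the group which they form. By uniqueness, $\bar U_v^*\xi=\xi-2v$.

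We compute the solutions of this equation for one $v\ne0$. Modulo $\tau^2$, the curve \eqref{eq:pencil0} has $x=u^{-2}+\tau(v^2u^2-u^4)$ and invariant differential
\[
-\frac{dx}{2y}=\bigl(1+\tau(3u^6-2v^2u^4)\bigr)du.
\]
Its primitive $u+\tau(\frac37u^7-\frac25v^2u^5)$ is additive for the group law, and takes the value $v(1+\tau v^6/35)$ at $u=v$. Dividing the primitive by $1+\tau v^6/35$ we obtain
\[
\xi_v=u+\frac{\tau}{35}(15u^7-14v^2u^5-v^6u)=u+\gamma_v\zeta,\qquad\gamma_v=\frac{15u^5+v^2u^3+v^4u}{35},
\]
and $\bar U_v^*\xi_v=\xi_v-2v$. So the rational function $(\xi-\xi_v)/\tau=(\gamma-\gamma_v)(u^2-v^2)$ has period $2v$, and is a constant $c_v$. Then
\[
\gamma_1-\gamma_2=\frac{c_2}{u^2-4}-\frac{c_1}{u^2-1}.
\]
This is impossible, since the left hand side is a non--zero polynomial.
\end{proof}

From now on $\Psi_0\in\QQ(u)$ is one fixed non--zero function given by Lemma \ref{lem:nonzero}.

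\begin{lemma}\label{lem:supply}
There is an integer $e_0\ge0$ such that, for each $N>e_0+1$, one can find
\[
\rho_0(u)=\sum_{j=N-1-e_0}^{N-1}c_ju^{-j},\qquad c_j\in\QQ,\quad c_{N-1}\ne0,
\]
with the following property. Let $\Gamma\supset\ZZ$ be a subgroup of $\CC$, and let $\rho$ be an integral linear combination of the functions $\rho_0(u-\alpha)$ with $\alpha\in2\Gamma$. Then $\rho\Psi_0=\Psi_w$ for a null word $w$ in $\Gamma$.
\end{lemma}

\begin{proof}
Let $\cR(\Gamma)$ be the $\ZZ$--span of the $\phi_w$, for $w$ a closed word in $\Gamma$. By \eqref{eq:F} it is a ring, stable under translation by $2\Gamma$. By \eqref{eq:cocycle}, $\Psi$ is additive on null words, and $\Psi_{ww'w^{-1}}=\phi_w\Psi_{w'}$ if $w$ is closed and $w'$ is null. Hence every element of $\cR(\Gamma)\Psi_0$ comes from a null word. It remains to find $\rho_0$ in $\cR(\ZZ)$.

By L\"uroth's theorem the fraction field of $\cR(\ZZ)$ is $\QQ(h)$ for a non--constant $h\in\QQ(u)$. The ramification points of $h$ form a finite set stable under $u\mapsto u+2$. So $h$ is unramified away from $\infty$, and has degree one.

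The function $\phi_{(1,1,-2)}(u+6)\in\cR(\ZZ)$ has a pole at $0$. Choose a finitely generated subalgebra $\mathcal B\subset\cR(\ZZ)\otimes\QQ$ which contains it and has fraction field $\QQ(u)$. Every valuation ring of $\QQ(u)$ containing $\mathcal B$ contains $1/u$, so $1/u$ lies in the normalization of $\mathcal B$. The conductor of $\mathcal B$ is a non--zero ideal of the normalization. Clearing the denominator of one of its elements, we find in it a non--zero polynomial $\chi$ in $1/u$. Thus $\chi\,\QQ[1/u]\subset\mathcal B$. Take for $e_0$ the degree of $\chi$, and for $\rho_0$ a suitable non--zero integral multiple of $u^{-(N-1-e_0)}\chi$.
\end{proof}

\subsection{Cuspidal points and test divisors}\label{ss:test}
Let now $k=\CC(\PP^1)$ and $\Lambda=E(k)$, and fix $N\ge1$. We regard $G$ as a group of birational selfmaps of $\PP^1\times\PP^2$, whose function field is $K=k(x,y)$.

Let $o\in\PP^1$, with a chosen local parameter $t$. We call $o$ \emph{cuspidal} if $a$ and $b$ vanish at $o$ to order at least $N+1$, and no point of $\Lambda$ specializes to the cusp of the fibre $C$. Modulo $t^{N+1}$ the cubic $E$ is then the constant curve $C$. So $p\mapsto u(p)$ defines a homomorphism
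\[
\lambda\colon\Lambda\to\CC[t]/(t^{N+1}),
\]
which we call the \emph{type} of $o$. We write $\lambda=\lambda_0+\varepsilon$, where $\lambda_0$ is the constant term.

Let $\cO$ be the local ring of $\PP^1\times\PP^2$ along $\{o\}\times C$. It has regular parameters $t$ and $\zeta=u^2z$. Moreover $\cO/(t)=\bar\cO$ and $\cO/(\zeta,t^{N+1})=\CC(u)[t]/(t^{N+1})$. For a closed word $w$ in $\Lambda$, we denote by $\phi_w,\Psi_w$ the functions attached to the word $\lambda_0(w)$, and we set
\[
\Phi_w=\prod_{n\in\Lambda}(u-\lambda(n))^{F_w(n)}\in\CC(u)[t]/(t^{N+1}).
\]
In this ring $\Phi_w=\phi_w\exp(\Log F_w)$, where for $F\in\QQ[\Lambda]$
\begin{equation}\label{eq:log}
\Log F=-\sum_{n\in\Lambda}F(n)\sum_{j=1}^N\frac{\varepsilon(n)^j}{j\,(u-\lambda_0(n))^j}.
\end{equation}

\begin{lemma}\label{lem:red}
Let $o$ be cuspidal and let $p\in\Lambda$. Then:
\begin{enumerate}
\item[(i)] $T_p^*$ is an automorphism of $\cO$, which induces $\bar T_{\lambda_0(p)}^*$ on $\bar\cO$;
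\item[(ii)] if $c\in\CC\setminus\lambda_0(\Lambda)$, then $T_p$ is a local isomorphism at the point $u=c$ of $\{o\}\times C$, and sends it to $u=c-\lambda_0(p)$;
\item[(iii)] if $w$ is closed, then $g_w^*u\equiv u$ modulo $\zeta$, and $g_w^*\zeta/\zeta\equiv\Phi_w$ modulo $(\zeta,t^{N+1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $p\ne O$. As $p$ avoids the cusp, $\nu=1/x_p$ is regular at $o$. From $u(p)^2=\nu/(1+a\nu^2+b\nu^3)$ we get $\nu\equiv\lambda(p)^2$ modulo $t^{N+1}$.

The function $\tau=z/(1-\nu x)$ is invariant under $T_p$ and lies in the maximal ideal of $\cO$. Consider the Weierstrass curve
\[
Y^2=X^3+aX+b+\tau(1-\nu X)
\]
over $\cO$. Its smooth locus is a group scheme, with sections $(x,y)$ and $p$, and their difference is $(T_p^*x,T_p^*y)$. In the closed fibre this difference is the point $u-\lambda_0(p)$, which is a generic point of $C$. So $T_p^*\cO\subset\cO$, and likewise for $T_{-p}$. Modulo $t$ this construction is the definition of $\bar T_{\lambda_0(p)}$. This proves (i).

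For (ii), argue in the same way over the local ring at $u=c$. There $1-\nu x$ is still a unit, and $c-\lambda_0(p)$ is again outside $\lambda_0(\Lambda)$.

For (iii), a closed word restricts to the identity on $E$, which gives the first congruence. Modulo $(\zeta,t^{N+1})$ we have $U_p^*u\equiv u-2\lambda(p)$ and $\zeta/\tau\equiv u^2-\lambda(p)^2$. So $U_p^*\zeta/\zeta$ is given by \eqref{eq:mult} with $v=\lambda(p)$. Multiplying along the word gives $\Phi_w$.
\end{proof}

Let $d\ge N$ and let $\psi\in\CC(u)[t]$ have non--zero constant term. The \emph{test divisor} $v[d,\psi]$ at $o$ is the monomial valuation which gives weights $1$ and $d+N+1$ to the regular parameters $t$ and $\zeta-t^d\psi$ of $\cO$. It is the rational divisor $t=0$ on the model
\begin{equation}\label{eq:model}
\zeta-t^d\psi=\eta\,t^{d+N+1},
\end{equation}
where $\eta$ is a new coordinate.

\begin{lemma}\label{lem:test}
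Let $w$ be a closed word in $\Lambda$. Then:
\begin{enumerate}
\item[(i)] $g_w$ sends $v[N+1,\psi]$ to $v[N+1,\tilde\psi]$ if and only if $\Phi_w=\tilde\psi/\psi$;
\item[(ii)] for $\psi\in\CC(u)$, the map $g_w$ fixes $v[N,\psi]$ if and only if $\Phi_w=1+t^N(\psi\Psi_w)'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $I_\psi=(t^{d+N+1},\zeta-t^d\psi)$. This is a valuation ideal of $v[d,\psi]$, and together with $t$ it determines the valuation. Its colength does not depend on $\psi$. So $g_w$ sends $v[d,\psi]$ to $v[d,\tilde\psi]$ if and only if $g_w^*(\zeta-t^d\tilde\psi)\in I_\psi$.

By Lemma \ref{lem:red} we can write $g_w^*u=u+A\zeta$ and $g_w^*\zeta\equiv\Phi_w\zeta+B\zeta^2$ modulo $t^{N+1}\zeta$, with $A,B\in\cO$. In $\cO/I_\psi=\CC(u)[t]/(t^{d+N+1})$ we have $\zeta=t^d\psi$ and $t^d\zeta^2=0$. Hence in this ring
\[
g_w^*(\zeta-t^d\tilde\psi)=t^d(\psi\Phi_w-\tilde\psi)+t^{2d}\psi\,(\psi B-\tilde\psi'A).
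\]
For $d=N+1$ the last term vanishes, and (i) follows.

In case (ii) the condition becomes $\Phi_w=1+t^N(\psi'\bar A-\psi\bar B)$, where the bar denotes the class in the residue field $\CC(u)$. Both this equation and the one in the statement imply $\phi_w=1$. When $\phi_w=1$ we have $\bar A=\Psi_w$, and $\bar B=-\Psi_w'$ by \eqref{eq:area}. So the two equations are equivalent.
\end{proof}

\subsection{Elliptic surfaces with assigned cuspidal points}
We have to prescribe the types of several cuspidal points without creating unwanted sections. We use two known results.

\begin{theorem}[Graber--Starr \cite{GS}]\label{thm:GS}
Let $\mathcal A$ be an abelian scheme over a dense open subset $W$ of $\PP^m_\CC$, with $m\ge2$. For a very general conic $\mathcal C\subset\PP^m$, restriction is a bijection between the sections of $\mathcal A$ over $W$ and those over $\mathcal C\cap W$.
\end{theorem}

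\begin{theorem}[{Andr\'e \cite{An}; see \cite[Theorem 1.1, Remark 1.3]{MaP}}]\label{thm:An}
Let $\mathcal X\to W$ be a smooth, proper morphism of varieties over $\Qb$, with $W$ irreducible. For some point of $W(\Qb)$, specialization is an isomorphism from the N\'eron--Severi group of the geometric generic fibre to that of the fibre over this point.
\end{theorem}

\begin{prop}\label{prop:family}
Let $\lambda^1,\ldots,\lambda^5\colon\ZZ^8\to\Qb[t]/(t^{N+1})$ be homomorphisms, with $\lambda^5$ injective. There are a cubic $E$ over $k=\CC(\PP^1)$ as in \S\ref{ss:group}, an isomorphism $E(k)\cong\ZZ^8$, and points $o_1,\ldots,o_5\in\PP^1$ with local parameters, such that:
\begin{enumerate}
\item[(i)] $o_i$ is cuspidal of type $\lambda^i$;
\item[(ii)] the $j$--invariant of $E$ has a pole of order $24+i$ at $o_i$.
\end{enumerate}
All these data can be defined over $\Qb$.
\end{prop}

\begin{proof}
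Let $\be_1,\ldots,\be_8$ be the standard basis of $\ZZ^8$. Let $\cP$ be the smooth, irreducible variety of tuples $(a,b,p_1,\ldots,p_8)$, where the $p_h$ are affine points of the smooth cubic $y^2=x^3+ax+b$.

First, $\cP\times{\rm PGL}_3$ is rational over $\Qb$. Embed the cubic by the basis $1,x,(y+y_{p_8})/(x-x_{p_8})$ of $H^0(2O+p_8)$, and then apply a projectivity. This identifies $\cP\times{\rm PGL}_3$ birationally with the variety of plane cubics endowed with eight points $O,p_1,\ldots,p_7$ and a non--zero regular $1$--form. The latter is birational to a line bundle over a Zariski locally trivial $\PP^1$--bundle over an open subset of $(\PP^2)^8$. Fix a birational map $\A^{18}\rto\cP\times{\rm PGL}_3$.

Second, the points of the universal cubic over $\CC(\cP)$ are generated by $p_1,\ldots,p_8$. Indeed they are the morphisms $E_0^8\to E_0$, where $E_0$ is the generic cubic over $\CC(a,b)$. Now ${\rm End}(E_0)=\ZZ$. Also $E_0$ has no non--zero point over $\CC(a,b)$, because for fixed $a$ it defines a rational elliptic surface with a fibre of type $II^*$. The group of points does not grow under purely transcendental extensions.

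Third, for each $i$ consider the following conditions on a point of $\cP(\CC(\!(t)\!))$:
\begin{equation}\label{eq:local}
\begin{gathered}
a\equiv b\equiv0,\quad u(p_h)\equiv\lambda^i(\be_h)\pmod{t^{N+1}},\\
1/y_{p_h}\in\CC[\![t]\!],\qquad{\rm ord}_t\,j=-24-i.
\end{gathered}
\end{equation}
They are open in the $t$--adic topology. They have a solution over $\Qb(\!(t)\!)$: take $a=-3t^{2N}$ and $b=t^{3N}(2+t^{24+i})$, and lift the points by Hensel's lemma. As $\cP$ is smooth, such solutions are Zariski dense. So there are $\gamma_i\in\Qb(\!(t)\!)^{18}$ and $c>0$ such that every point of $\gamma_i+t^c\,\CC[\![t]\!]^{18}$ gives a point of $\cP$ satisfying \eqref{eq:local}.

Choose $\gamma\in\Qb(T)^{18}$ with $\gamma(i+t)\equiv\gamma_i$ modulo $t^c$ for $i=1,\ldots,5$. Pull back the universal cubic by
\[
\A^1\times\A^{18}\rto\A^{18},\qquad(T,\xi)\longmapsto\gamma(T)+\xi\prod_{i=1}^5(T-i)^c.
\]
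This is again a purely transcendental extension. We obtain an elliptic scheme over an open subset of $\PP^{19}$, whose sections are generated by the $p_h$. A general conic meets the hyperplane $T=i$ transversally at affine points. At one of them, $o_i$, conditions \eqref{eq:local} hold with $t=T-i$. By Theorem \ref{thm:GS}, over a very general conic the $p_h$ still generate the group of sections.

It remains to find such a conic over $\Qb$. Replace the variety of conics by an open subset of a generically finite cover, so that the associated elliptic surfaces form a smooth, projective family. We may assume that the sections and the fibre components of the geometric generic member extend over this family. The N\'eron--Severi group of that member is generated by $O$, the $p_h$ and curves contained in fibres. By Theorem \ref{thm:An}, the same is true for some member defined over $\Qb$, and hence for its extension to $\CC$. This surface is regular, so the $p_h$ generate $E(k)$. They are independent because $\lambda^5$ is injective. All points of $E(k)$ avoid the cusps, since the generators do. Finally $ab\ne0$, since $j$ is not constant.
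\end{proof}

\section{The universality theorem}\label{sec:thm}

We come to the main result.

\begin{theorem}\label{thm:main}
Let $r\ge3$ and let $\approx$ be a recursively enumerable equivalence relation on $\NN$. There are a form $H(s;x_0,\ldots,x_r)$ with coefficients in $\Qb[s]$, and a computable sequence of integers $s_i$, such that:
\begin{enumerate}
\item[(i)] $D_i=\{H(s_i;x_0,\ldots,x_r)=0\}\subset\PP^r$ is a reduced hypersurface with thirteen irreducible components;
\item[(ii)] $D_i$ and $D_j$ are Cremona equivalent if and only if $i\approx j$.
\end{enumerate}
\end{theorem}

We construct sets $V_s$ of prime divisors of $\PP^1\times\PP^2$, show that their equivalence is connectedness in a graph, and then realize them as hypersurfaces.

\subsection{The construction}
Let $P=\sum c_{ij}m^im'^j$ be given by Lemma \ref{lem:graph}, and let $e$ be its degree. With $e_0$ as in Lemma \ref{lem:supply}, set
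\[
N=2(e+e_0)+8,\qquad\theta=2^{1/(N+2)},
\]
and let $\rho_0$ be the function which that lemma provides for this $N$. Let $\varpi\colon\QQ(\theta)\to\QQ$ be the last coordinate in the basis $1,\theta,\ldots,\theta^{N+1}$. Put
\[
Q(u)=\sum_{i,j}c_{ij}\binom{i+j}{j}^{-1}\theta^{N+1-j}u^{i+j}.
\]
Since $e<N+2$, the binomial formula gives
\begin{equation}\label{eq:Q}
\varpi\bigl(Q(m+\theta m')\bigr)=P(m,m')\qquad\text{for}\quad m,m'\in\ZZ.
\end{equation}

Apply Proposition \ref{prop:family} to the following homomorphisms on $\Lambda=\ZZ^8$:
\begin{align*}
\lambda^1(n)&=n_1+\theta n_2+n_3t+n_4t^2,\\
\lambda^2(n)&=n_1+\theta n_2+(n_5+\theta n_6)t+(n_7+\theta^3n_8)t^2,\\
\lambda^3(n)&=n_1+n_3t,\\
\lambda^4(n)&=n_2+n_3t,\\
\lambda^5(n)&=\theta n_1+\theta^2n_2+\cdots+\theta^8n_8.
\end{align*}
Write $\Phi_w^i$ and $\Log^i$ for the objects of \S\ref{ss:test} at $o_i$. The types $\lambda^1$ and $\lambda^2$ have the same constant term. Hence a closed word $w$ has \emph{the same} function $\Psi_w$ at $o_1$ and at $o_2$, and below $\Psi_w$ denotes this function.

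Set $X_h=X^{\be_h}$ and
\[
J=\sum_{h=3}^8\Theta(X_h)\,\ZZ[2\Lambda]\subset\ZZ[\Lambda].
\]
The next claim attaches an element of $J$ to each even edge of $\mathfrak G(P)$.

\begin{claim}\label{cl:blocks}
There are an integer $M>0$ and a rational number $\mu\ne0$ with the following property. Let $m,m'$ be even, with $P(m,m')=0$, and put $\alpha=m+\theta m'$. Then some $F_{m,m'}\in J$ satisfies
\begin{align*}
\Log^1F_{m,m'}&=Mt^N\rho_0'(u-\alpha),&\Log^3F_{m,m'}&=\mu t^N(u-m)^{-N},\\
\Log^2F_{m,m'}&=Mt^N\bigl(Q(u)\rho_0(u-\alpha)\bigr)',&\Log^4F_{m,m'}&=\mu t^N(u-m')^{-N}.
\end{align*}
\end{claim}

\begin{proof}
Let $\ba=(a_3,\ldots,a_8)$ be a multi--index with $|\ba|\le N$ and with some $a_h\ge3$. The substitution $X_h=\exp\xi_h$ maps $\QQ[X_3^{\pm2},\ldots,X_8^{\pm2}]$ onto $\QQ[\xi_3,\ldots,\xi_8]/(\xi_3,\ldots,\xi_8)^{N+1}$. It sends $\Theta(X_h)$ to a unit times $\xi_h^3$. So there is $F_\ba\in J\otimes\QQ$, involving only $X_3,\ldots,X_8$, whose image is $\xi^\ba/\ba!$. This means that
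\[
\sum_nF_\ba(n)\,n_3^{b_3}\cdots n_8^{b_8}=\delta_{\ba,\mathbf b}\qquad\text{for}\quad|\mathbf b|\le N.
\]
For $i\le4$, the constant term $\lambda^i_0$ involves only $n_1,n_2$, while $\varepsilon^i=\lambda^i-\lambda^i_0$ involves only $n_3,\ldots,n_8$. Therefore \eqref{eq:log} gives
\begin{equation}\label{eq:block}
\Log^i(X_1^mX_2^{m'}F_\ba)=-\frac{(|\ba|-1)!}{\ba!}\cdot\frac{\prod_h\varepsilon^i(\be_h)^{a_h}}{\bigl(u-\lambda_0^i(m\be_1+m'\be_2)\bigr)^{|\ba|}}.
\end{equation}

Let $0\le l\le e+e_0$, so that $N-2l\ge8$. We use two kinds of multi--indices.

First take $\ba=(N-2l,l,0,0,0,0)$. For $i=1$, \eqref{eq:block} is a non--zero rational multiple of $t^N(u-\alpha)^{l-N}$. For $i=2$ it is zero. For $i=3,4$ it is zero if $l>0$. If $l=0$, it is the value for $i=1$ with $\alpha$ replaced by $m$, respectively $m'$.

Next take $a_3=a_4=0$, $a_5+a_6=N-2l$ and $a_7+a_8=l$. Then \eqref{eq:block} is zero for $i=1,3,4$. For $i=2$ it is a non--zero rational multiple of
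\[
\theta^{a_6+3a_8}\,t^N(u-\alpha)^{l-N}.
\]
The exponent $a_6+3a_8$ takes all values from $0$ to $N+l$. These powers of $\theta$ span $\ker\varpi$ if $l=0$, and all of $\QQ(\theta)$ if $l>0$.

Now $\rho_0'(u-\alpha)$ is a rational combination of the $(u-\alpha)^{l-N}$ with $0\le l\le e_0$. Let $c\neq0$ be its coefficient for $l=0$. Likewise $(Q(u)\rho_0(u-\alpha))'$ is a combination over $\QQ(\theta)$ of the $(u-\alpha)^{l-N}$ with $0\le l\le e+e_0$. Its coefficient for $l=0$ is $c\,Q(\alpha)$, which lies in $\ker\varpi$ by \eqref{eq:Q}.

So a rational combination of the elements $X_1^mX_2^{m'}F_\ba$ solves the four equations with $M=1$ and $\mu=c$. Since $\alpha\in\ZZ[\theta]$, the denominators in this combination are bounded independently of $m,m'$. Only finitely many $F_\ba$ occur, and $X_1^mX_2^{m'}\in\ZZ[2\Lambda]$. Thus one integer $M$ multiplies all these combinations into $J$, and we put $\mu=Mc$.
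\end{proof}

For $s\in\CC$, let $V_s$ be the set of the following thirteen prime divisors of $K=k(x,y)$:
\begin{itemize}
\item the divisors $E,R_0,\ldots,R_6$ of \S\ref{ss:group}, which dominate $\PP^1$;
\item the test divisors $v[N,1/\Psi_0]$ at $o_1$ and $v[N,Q/\Psi_0]$ at $o_2$;
\item the test divisors $v[N+1,\,1+\mu t^N(u-s)^{-N}]$ at $o_3$ and $v[N+1,1]$ at $o_4$;
\item the exceptional divisor of the blow--up of the point $u=1$ of $\{o_5\}\times C$.
\end{itemize}
The first one is birational to the minimal elliptic surface $\cE\to\PP^1$ with generic fibre $E$. The other twelve are rational surfaces. Only the one over $o_3$ depends on $s$.

\subsection{The proof of Theorem \ref{thm:main} for $r=3$}

\begin{claim}\label{cl:rigid}
The sets $V_s$ and $V_{s'}$ are equivalent if and only if there is a closed word $w$ in $\Lambda$ such that, with $\rho=\Psi_w/\Psi_0$,
\begin{equation}\label{eq:system}
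\begin{aligned}
\Phi_w^1&=1+t^N\rho',&\qquad\Phi_w^3&=1+\mu t^N\bigl((u-s')^{-N}-(u-s)^{-N}\bigr),\\
\Phi_w^2&=1+t^N(Q\rho)',&\Phi_w^4&=1.
\end{aligned}
\end{equation}
\end{claim}

\begin{proof}
Let $g(V_s)=V_{s'}$. We have $12\chi(\cO_\cE)\ge\deg j>24$, so $p_g(\cE)\ge2$. In particular $E$ is the only member of $V_s$ which is not ruled. So $g$ fixes $E$ and preserves $\Omega(E)$.

By \S\ref{ss:prime} this space has dimension $p_g(\cE)$. The ratios of its elements lie in $k$, because $K_{\PP^2_k}+E\sim0$. Hence $k$ is the algebraic closure in $K$ of the field generated by these ratios, and $g$ induces an automorphism of $\PP^1$.

This automorphism preserves the function $j$, since $g$ restricts to a birational selfmap of $\cE$. It permutes the $o_i$, which are the images of the members of $V_s$ not dominating $\PP^1$. The poles of $j$ at these five points have different orders, so the automorphism is the identity. Thus $g\in G$, and $g$ is $g_w$ or $\iota g_w$ for some word $w$, by Proposition \ref{prop:G}.

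Let $p$ be the sum of the letters of $w$. As $1\notin\lambda^5(\Lambda)$, Lemma \ref{lem:red}(ii) shows that $g$ is a local isomorphism at the point $u=1$ over $o_5$. It sends this point to $1-2\lambda^5(p)$ if $g=g_w$, and to $2\lambda^5(p)-1$ if $g=\iota g_w$. So $g$ fixes the divisor over $o_5$ if and only if $g=g_w$ with $p=0$.

Finally, for a closed word $w$, Lemma \ref{lem:test} says that \eqref{eq:system} holds exactly when $g_w$ carries the four test divisors of $V_s$ to those of $V_{s'}$.
\end{proof}

\begin{claim}\label{cl:conn}
Let $s,s'$ be even integers. Then $V_s$ and $V_{s'}$ are equivalent if and only if the rows $s$ and $s'$ are connected in $\mathfrak G(P)$.
\end{claim}

\begin{proof}
Suppose that a closed word $w$ satisfies \eqref{eq:system}. Then $\Log^iF_w=\Phi_w^i-1$ for $i\le4$. Define
\[
f(m,m')=\sum_{n_1=m,\ n_2=m'}F_w(n)\,n_3^N,
\]
and let $\alpha=m+\theta m'$. By \eqref{eq:log} at $o_1$, the poles of $\rho'$ have order at most $N$, and the coefficient of $(u-\alpha)^{-N}$ in $\rho'$ is $-f(m,m')/N$. So $\rho$ has a pole of order at most $N-1$ at $\alpha$, and the same coefficient in $(Q\rho)'$ is $-Q(\alpha)f(m,m')/N$. Comparing with \eqref{eq:log} at $o_2$ we get
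\[
Q(\alpha)f(m,m')=\sum_{n_1=m,\ n_2=m'}F_w(n)\,(n_5+\theta n_6)^N.
\]
The right hand side lies in $\ker\varpi$. By \eqref{eq:Q}, it follows that $Pf=0$. The coefficients of $t^N(u-m)^{-N}$ at $o_3$ and of $t^N(u-m')^{-N}$ at $o_4$ give
\[
\sum_{m'}f(m,m')=-N\mu\,(\delta_{m,s'}-\delta_{m,s}),\qquad\sum_mf(m,m')=0.
\]
Thus $-f/(N\mu)$ is a flow, and $s,s'$ are connected.

Conversely, suppose they are connected. By Lemma \ref{lem:graph}(i) there is an integral flow $f$ from $s$ to $s'$ supported on even pairs. Put
\[
F=\sum f(m,m')F_{m,m'}\in J,\qquad\rho=M\sum f(m,m')\,\rho_0(u-m-\theta m').
\]
By \eqref{eq:F} we have $F=F_{w_1}$, where $w_1$ is a product of words $(p,\be_h,\be_h,-2\be_h,-p)^{\pm1}$ with $h\ge3$. For $i\le4$ one has $\lambda_0^i(\be_h)=0$, so $g_{w_1}$ reduces to the identity modulo $t$ at $o_i$. In particular $\phi_{w_1}=1$ at these four points, and $\Psi_{w_1}=0$.

The homomorphism $\lambda_0^1=\lambda_0^2$ identifies $\ZZ\be_1+\ZZ\be_2$ with $\ZZ+\ZZ\theta$. So Lemma \ref{lem:supply} gives a null word $w_2$ in $\Lambda$ with $\Psi_{w_2}=\rho\Psi_0$. The closed word $w=w_1w_2$ has $F_w=F$ and $\Psi_w=\rho\Psi_0$. Moreover $\Phi^i_w=\exp(\Log^iF)$ for $i\le 4$. By Claim \ref{cl:blocks} and \eqref{eq:flow}, it satisfies \eqref{eq:system}.
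\end{proof}

To finish, treat $s$ as an indeterminate. The members of $V_s$ are then geometrically irreducible prime divisors of a rational threefold over $\Qb(s)$. Lemma \ref{lem:real} gives a birational map to $\PP^3$, defined over $\Qb(s)$, which turns them into the components of a reduced surface $H=0$. We may take the coefficients of $H$ in $\Qb[s]$.

The model \eqref{eq:model} of the divisor over $o_3$ varies algebraically with $s$, and the other divisors are constant. So the map, and the fact that it is a local isomorphism along each divisor, spread out over a non--empty open subset of the $s$--line. For all values of $s$ outside a finite set, $H=0$ is therefore a reduced surface whose set of components is equivalent to $V_s$. Choose the $s_i$ by Lemma \ref{lem:graph}(ii), large enough to avoid this finite set. Claim \ref{cl:conn} now gives the theorem for $r=3$.

\subsection{The proof of Theorem \ref{thm:main} for $r\ge4$}
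Let $Y\subset\PP^1\times\PP^{r-2}$ be a general hypersurface of bidegree $(1,r)$, defined over $\Qb$. It is smooth and rational. The projection $Y\to\PP^1$ is a Lefschetz pencil, and it is smooth over the critical values of $\cE\to\PP^1$, which include the $o_i$. Put $\tilde k=\CC(Y)$. The field $\tilde K=\tilde k(x,y)$ is purely transcendental of degree $r$.

Realize $v\in V_s$ as a divisor on a smooth threefold $X\to\PP^1$. Exactly one divisor $\tilde v$ of $X\times_{\PP^1}Y$ dominates it, and $\tilde v$ depends only on $v$. Let $\tilde V_s$ be the set of the $\tilde v$. We show that $\tilde V_s,\tilde V_{s'}$ are equivalent if and only if $V_s,V_{s'}$ are. The theorem then follows from Lemma \ref{lem:real} exactly as for $r=3$.

An equivalence between $V_s$ and $V_{s'}$ lies in $G$, so it extends to $\tilde K$. Conversely, let $g(\tilde V_s)=\tilde V_{s'}$. The variety $\cE\times_{\PP^1}Y$ is a smooth divisor in $\cE\times\PP^{r-2}$. By adjunction its canonical bundle is the pull--back of the very ample bundle $\cO_Y(p_g(\cE),1)$. The other twelve divisors are ruled. So $g$ fixes $\tilde E$, and it preserves the field generated by the ratios of elements of $\Omega(\tilde E)$, which is $\tilde k$.

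As before, $g$ fixes $j$. Hence it preserves $k$, which is the algebraic closure of $\CC(j)$ in $\tilde k$. As in Claim \ref{cl:rigid}, it is the identity on $k$. Thus $g$ induces a birational selfmap $h$ of $Y$ over $\PP^1$. The restriction to $\tilde k$ of the member of $\tilde V_s$ over $o_i$ is the valuation of the fibre of $Y$ over $o_i$, so $h$ fixes this valuation. It follows that ${\rm id}\times h$ fixes every member of $\tilde V_s$ and of $\tilde V_{s'}$. Composing with its inverse, we may assume that $g$ is the identity on $\tilde k$.

By Proposition \ref{prop:G} over $\tilde k$, it now suffices to show that $E(\tilde k)=E(k)$, for then $g\in G$ and $g(V_s)=V_{s'}$. A point of $E(\tilde k)\setminus E(k)$ would be a non--constant map over $k$ from the generic fibre of $Y$ to $E$. For $r\ge5$ this fibre is a smooth hypersurface of dimension at least two, and has no non--zero regular $1$--forms. For $r=4$ it is a plane quartic, and such a map would give a two--dimensional monodromy invariant subspace of its first cohomology. This contradicts the irreducibility of the monodromy of a Lefschetz pencil. The proof of Theorem \ref{thm:main} is complete.\qed

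\section{Applications}\label{sec:appl}

In this section $r\ge3$, and hypersurfaces are reduced and given by equations over $\Qb$. We begin with the answer to Problem \ref{prob}.

\begin{corollary}\label{cor:undec}
There are a number field $\kappa$ and a hypersurface $D\subset\PP^r$ defined over $\kappa$ with the following property. No algorithm decides whether a hypersurface of the same degree, defined over $\kappa$, is Cremona equivalent to $D$.
\end{corollary}

\begin{proof}
Let $A\subset\NN$ be a recursively enumerable, non--recursive set containing $0$. Apply Theorem \ref{thm:main} to the relation whose classes are $A$ and the single points outside $A$. Take $D=D_0$, and let $\kappa$ be generated by the coefficients of $H$.
\end{proof}

In particular there is no criterion in the style of Theorem \ref{thm:KM}, even if one allows infinitely many computable invariants.

\begin{corollary}\label{cor:inv}
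For hypersurfaces of $\PP^r$ the following hold.
\begin{enumerate}
\item[(i)] There is no computable function $B$ such that any two Cremona equivalent hypersurfaces $D,D'$ are related by a transformation of degree at most $B(D,D')$.
\item[(ii)] There is no computable function $I(D,m)\in\ZZ$ such that $D,D'$ are Cremona equivalent exactly when $I(D,m)=I(D',m)$ for all $m\in\NN$.
\end{enumerate}
\end{corollary}

\begin{proof}
The inverse of a transformation of degree at most $d$ has degree at most $d^{r-1}$. So the existence of an equivalence of degree at most $d$ between $D$ and $D'$ is a first order statement about their coefficients. It is decidable by elimination of quantifiers; compare \cite{Tr}. Hence (i) follows from Corollary \ref{cor:undec}.

Letting $d$ grow, we see that Cremona equivalence is recursively enumerable. A function as in (ii) would make non--equivalence recursively enumerable as well, and then equivalence would be decidable.
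\end{proof}

Theorem \ref{thm:main} also shows that other classification problems embed in this one. Birationality of varieties over $\Qb$ and isomorphism of finitely presented groups are recursively enumerable equivalence relations. Hence:

\begin{corollary}
There is an algorithm which attaches to every irreducible variety over $\Qb$, of any dimension, a member of one fixed one--parameter family of surfaces in $\PP^3$, in such a way that two varieties are birational if and only if the two surfaces are Cremona equivalent. The same holds for finitely presented groups up to isomorphism.
\end{corollary}

We end by returning to the point of view of Theorem \ref{thm:CC}.

\begin{prop}\label{prop:contr}
Let $r=3$ and let $D_i$ be the surfaces constructed in \S\ref{sec:thm}. There is an irreducible surface $\Sigma\subset\PP^3$ with the following property. For every $i$, some Cremona transformation contracts the twelve rational components of $D_i$ and maps the remaining component birationally onto $\Sigma$.
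\end{prop}

\begin{proof}
On $\PP^1\times\PP^2$ the centres of the members of $V_s$ do not depend on $s$, and only $E$ and $R_0$ are divisors. Apply to the second factor a quadratic transformation based at two general points of the line at infinity and at a general point of the plane. It contracts $R_0$ and does not contract $E$. It is a morphism at the generic points of the other eleven centres, so their images are not divisors. Finally, choose a chart $\A^1\times\A^2$ meeting all thirteen centres, and embed it in $\PP^3$.
\end{proof}

\end{document}
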